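\documentclass{amsart}
\usepackage{amssymb,amsfonts,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Two weight boundedness for rational kernels]{A two weight $T1$ theorem for all rational kernels, and for singular integrals along algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ and $\omega$ be arbitrary locally finite positive Borel measures on $\C$. Let $K(z,w)$ be any rational function of two complex variables or, more generally, any product of complex powers of polynomials and their conjugates, multiplied by a measurable kernel of finite rank. We show that an operator with kernel $K$ is bounded from $L^2(\sigma)$ to $L^2(\omega)$ if and only if a Muckenhoupt condition holds on products of annuli, and the operator and its dual satisfy testing conditions on polynomials over squares. There are no side conditions on the measures, and the singular curve of $K$ may have arbitrary singularities. The constants depend only on the degree, the exponents and the rank, and not on the coefficients. We also show that the corresponding testing theorem fails for rational kernels on $\C^2\times\C^2$.
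\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The two weight problem for a kernel $K$ asks for a description of the pairs of measures for which
\begin{equation}\label{two weight}
\int\Big|\int K(z,w)f(w)\,d\sigma(w)\Big|^2d\omega(z)\lesssim\int|f|^2d\sigma .
\end{equation}
The Hilbert, Cauchy and Beurling transforms have rational kernels, and so does the Bergman projection after a reflection of one variable. In this paper we solve the problem for all rational kernels at once.

\subsection{A brief history of the two weight $T1$ theorem}

Sawyer \cite{Saw} characterized (\ref{two weight}) for fractional and Poisson integrals by testing the operator and its dual on indicators of cubes. Nazarov, Treil and Volberg conjectured that such tests, together with a Muckenhoupt condition, also suffice for the Hilbert transform; see \cite{Vol}. This was proved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LaSaShUr} and Lacey \cite{Lac}, and was extended to measures with common atoms by Hyt\"onen \cite{Hyt}.

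Our starting point is the theorem of Sawyer, Shen and Uriarte-Tuero \cite{SaShUr} for fractional singular integrals in $\R^n$; see also Lacey and Wick \cite{LaWi}. It allows common atoms and biLipschitz images of cubes, but it assumes energy conditions on the measures, and its authors conjectured that these can be dropped. The energy conditions turned out not to be necessary \cite{SaShUr2}. Very recently Li, Shen, Volberg and Wick \cite{LiShVoWi} proved the conjecture for the vector Riesz transform in every dimension, and they also discuss fractional orders. Cao, Li and Zhou \cite{CaLiZh} obtained a testing theorem for the Bergman projection.

In these theorems the kernel is singular along a single smooth graph, and its size is a power of the distance to that graph. We ask how much of this structure is needed.

\begin{problem}
Does every rational kernel have a two weight $T1$ theorem?
\end{problem}

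The polar curve of a rational function has several branches. These may cross, touch or form cusps, and they may coalesce with each other or with the zero set as the coefficients vary. Partial fractions do not reduce matters to the Cauchy transform, because a testing condition for a sum says nothing about the summands. One weight sufficient conditions are known for some kernels with several singular lines, see for instance \cite{RiUr}, but we know of no earlier characterization of (\ref{two weight}) in this generality.

We answer the question affirmatively, with testing on polynomials and with constants independent of the coefficients. The theorem also covers complex powers of polynomials and matrix weights.

\subsection{Outline of the proof and sources}

The proof has three parts. First we prove a $T1$ theorem with matrix weights for a kernel that is singular along one biLipschitz graph, using kernel estimates only above a prescribed scale. Second, we apply it inductively to clusters of nearly parallel branches. Third, we dominate the part of the operator away from the curve by matrix weighted Hardy operators. We use matrix weights even for scalar kernels: we insert a power of the defining polynomial as a numerator, and this removes the difficulty caused by common atoms and by the scales inside a cluster.

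The first part uses the random grids of \cite{NTV} and the weighted Alpert projections of \cite{RaSaWi}. Three ingredients are shared with \cite{LiShVoWi}: cancellation of high order in place of energy, a weighted sum of the masses of the ancestors of a cube, and a passage from averages to polynomials through matrix Carleson embedding. The stopping time used there compares two scalar masses. We replace it by a linear damping recursion, which makes sense for matrices. Lemma \ref{embedding} adapts the Bellman function with a parameter of Culiuc and Treil \cite{CuTr}, an idea they credit to Nazarov. For dyadic operators with matrix measures see \cite{BiCuTrWi}.

Organizing an operator according to clusters of algebraic branches goes back to Phong and Stein \cite{PhSt}. Lemma \ref{monomial} is a one variable case of monomialization on annuli; compare \cite{BiNo}. Hardy inequalities related to Lemma \ref{Hardy} are studied in \cite{Ryc} and \cite{Har}.

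\section{Statements of results}

We fix an integer $N\geq1$. Unless stated otherwise, constants depend only on $N$. We write $B(z,r)$ for an open disc, and $|\cdot|$ for the Hilbert--Schmidt norm of a matrix.

\subsection{Standard kernels adapted to a curve}

Let $P_1,P_2,\dots$ be finitely many nonconstant polynomials in $\C[z,w]$ whose product $P$ has degree at most $N$, and let $e_i\in[-N,N]$. Put
\[
Z=\{P=0\}\subset\C^2,\qquad M=\prod_i|P_i|^{e_i}.
\]

\begin{definition}
A smooth function $k$ on $\C^2\setminus Z$ is \emph{standard of order} $\kappa$ if
\begin{equation}\label{standard}
|\nabla_z^i\nabla_w^jk(z,w)|\leq C_{CZ}\,M(z,w)\,t_1^{-i}t_2^{-j},\qquad 0\leq i,j\leq\kappa,
\end{equation}
whenever $B(z,t_1)\times B(w,t_2)$ is disjoint from $Z$. The gradients are real gradients. A \emph{power kernel} is a function
\[
k=\prod_iP_i^{\alpha_i}\overline{P_i}^{\,\beta_i},\qquad\alpha_i,\beta_i\in\C,\quad\alpha_i-\beta_i\in\mathbb{Z},\quad|\alpha_i|+|\beta_i|\leq N .
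\]
For a power kernel we take $e_i=\operatorname{Re}(\alpha_i+\beta_i)$, so that $M=|k|$.
\end{definition}

Power kernels are standard of every order, with $C_{CZ}$ depending only on $N$ and $\kappa$. Indeed, factoring $P_i$ in each variable gives $|\partial_z\log P_i|\leq2N/t_1$ and $|\partial_w\log P_i|\leq2N/t_2$ on the bidisc of half the radii, and Cauchy's estimates do the rest.

Let $\sigma$ and $\omega$ be locally finite positive Borel measures on $\C$. Let $a\in L^2_{loc}(\omega)$ and $b\in L^2_{loc}(\sigma)$ be matrix valued functions with the same number $m\leq N$ of rows, and with at most $N$ columns. Our kernels are
\[
K(z,w)=k(z,w)\,a(z)^*b(w),
\]
and they act on vector valued functions. The scalar case is $a=b=1$.

\subsection{The norm inequality and the testing conditions}

By a \emph{square} we mean a half open square with sides parallel to the axes and dyadic rational vertices. A \emph{test function} for $\sigma$ is a function $\mathbf{1}_Qb^*p$, where $Q$ is a square and $p$ is a $\C^m$-valued polynomial in $w,\bar w$ of degree at most $\kappa$. Let $\mathcal{S}_\sigma\subset L^2(\sigma)$ be their span. It is dense in the orthogonal complement of $\{f:bf=0\}$, and so it is dense in $L^2(\sigma)$ in the scalar case. Define $\mathcal{S}_\omega$ in the same way, using $a$.

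In the spirit of \cite{Hyt}, an \emph{operator $T$ with kernel $K$} is a sesquilinear form $\langle Tf,g\rangle$ on $\mathcal{S}_\sigma\times\mathcal{S}_\omega$ such that
\[
\langle Tf,g\rangle=\iint\langle K(z,w)f(w),g(z)\rangle\,d\sigma(w)\,d\omega(z)
\]
whenever $g$ and $f$ are supported in squares $X$ and $Y$ with $(\overline X\times\overline Y)\cap Z=\emptyset$. No continuity is assumed. Let $\mathfrak{N}\in[0,\infty]$ be the best constant in
\[
|\langle Tf,g\rangle|\leq\mathfrak{N}\,\|f\|_{L^2(\sigma)}\|g\|_{L^2(\omega)} .
\]
The \emph{testing constant} $\mathfrak{T}$ is the best constant when $f$ is restricted to single test functions. The dual constant $\mathfrak{T}^*$ is the best constant when $g$ is so restricted.

\subsection{Annuli and $\mathcal{A}_2$}

An \emph{annulus} is a set $E=\{r<|z-z_0|<R\}$ with $0\leq r<R\leq\infty$. For $\lambda\geq1$ put $\lambda E=\{r/\lambda<|z-z_0|<\lambda R\}$. A product of annuli $E\times F$ is \emph{admissible} if $2E\times2F$ is disjoint from $Z$.

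\begin{definition}
The Muckenhoupt constant is
\[
\mathcal{A}_2=\sup_{E\times F\ \mathrm{admissible}}\ \iint_{E\times F}M(z,w)^2\,|a(z)^*b(w)|^2\,d\omega(z)\,d\sigma(w).
\]
\end{definition}

For a power kernel the integrand is $|K|^2$. For $K=1/(z-w)$, a punctured disc paired with the exterior of a larger disc gives a one-tailed condition with holes, of the kind used in \cite{Hyt} and \cite{SaShUr}.

\subsection{Statement of the Theorems}

\begin{theorem}\label{main}
There is $\kappa=\kappa(N)$ such that the following holds for all $\sigma,\omega,a,b$ as above, and for every operator $T$ with kernel $K=k\,a^*b$.
\begin{enumerate}
\item If $k$ is standard of order $\kappa$, then
$\mathfrak{N}\lesssim C_{CZ}\sqrt{\mathcal{A}_2}+\mathfrak{T}+\mathfrak{T}^*$.
\item If $k$ is a power kernel, in particular if $k$ is rational, then
\[
\mathfrak{N}\approx\sqrt{\mathcal{A}_2}+\mathfrak{T}+\mathfrak{T}^* .
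\]
\end{enumerate}
The implied constants depend only on $N$.
\end{theorem}

\begin{example}
Part (2) applies to each of the following.
\begin{enumerate}
\item Singular integrals with rational shifts $R_j$ and locally square integrable coefficients,
\[
K(z,w)=\sum_j\frac{u_j(z)v_j(w)}{R_j(z)-w}.
\]
Over a common denominator, the numerator has finite rank.
\item The kernels $|P(x,y)|^{-s}$ and $\operatorname{sgn}P(x,y)\,|P(x,y)|^{-s}$ on the line, for any real polynomial $P$ and any $s\in\C$.
\item The planar Riesz transforms of every order, each of their components separately, and their iterated commutators with a symbol $h$. For the last two, take $a^*b$ to be $\operatorname{Re}(z-w)$ or $(h(z)-h(w))^j$.
\end{enumerate}
\end{example}

For rational kernels the Muckenhoupt condition can itself be replaced by tests. We state this for finite matrices. Call $f$ \emph{elementary} if it is a test function, or if $f=\mathbf{1}_F(\bar w-\bar w_0)^qb^*e$, where $F$ is an annulus centered at $w_0$, $q$ is an integer with $|q|\leq N$, and $e\in\C^m$.

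\begin{theorem}\label{finite}
Let $k$ be a rational power kernel, and let $\sigma,\omega$ have finite supports whose product misses $Z$. Then the integral operator with kernel $K$ satisfies
\[
\|T\|\approx\sup_{f\ \mathrm{elementary}}\frac{\|Tf\|}{\|f\|}+\mathfrak{T}^* .
\]
\end{theorem}

By the spectral theorem, this determines up to a constant the norm of the solution $X$ of any uniquely solvable equation $\sum_{i+j\leq N}p_{ij}A^iXB^j=Y$, where $A,B$ are normal matrices of any size and $Y$ has rank at most $N$.

The restriction to one complex variable on each side is essential.

\begin{theorem}\label{failure}
On $\C^2\times\C^2$ let $\varrho=z_2-w_2-(z_1-w_1)^2$ and $k=\varrho^{-1}-(\varrho-1)^{-1}$. For every integer $R\geq4$ there are finitely supported measures on $\R^2$, whose product avoids the poles, such that $\|T\|\geq R/4$, while
\[
\|Tf\|\leq C\sqrt R\,\|f\|,\qquad\|T^*g\|\leq C\sqrt R\,\|g\|
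\]
for all semialgebraic $f$ and $g$. Here $C$ depends only on the complexity of $f$ and $g$.
\end{theorem}

\begin{remark}
Let $\eta$ be smooth, equal to $0$ near $0$ and to $1$ near $\infty$. The truncations $\eta(|P|/\varepsilon)k$ of a power kernel are standard uniformly in $\varepsilon$. The proof of necessity uses only compact sets off $Z$. Hence the truncated operators are uniformly bounded if and only if $\mathcal{A}_2<\infty$ and their testing constants are uniformly bounded.
\end{remark}

\begin{remark}
Our tests involve polynomials, and the norm of the image is taken over the whole plane. For the vector Riesz transform, \cite{LiShVoWi} proves that local tests on indicators suffice. We do not obtain that refinement. We also make no claim about the kernels of smoothness $1+\delta$ allowed in \cite{SaShUr}.
\end{remark}

\section{Necessity of the $\mathcal{A}_2$ condition}

Here we deduce part (2) of Theorem \ref{main}, and Theorem \ref{finite}, from part (1). Clearly $\mathfrak{T},\mathfrak{T}^*\leq\mathfrak{N}$, so the task is to bound $\mathcal{A}_2$.

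Let $\lambda$ be large. An annulus $E$ is covered by at most $C_\lambda$ annuli $E'$ with $\lambda E'\subset2E$: take $\{\lambda r<|z-z_0|<R/\lambda\}$, and cover the rest by small punctured discs. Thus it is enough to consider annuli $E,F$, centered at $z_0,w_0$, for which $\lambda E\times\lambda F$ misses $Z$.

For $z\in\lambda E$, each root of $P_i(z,\cdot)$ lies in the inner or the outer complementary component of $\lambda F$. By the argument principle, the number $q$ of inner roots does not depend on $z$. Factoring gives
\[
\frac{P_i(z,w)}{P_i(z,w')}=\Big(\frac{w-w_0}{w'-w_0}\Big)^q\big(1+O(\lambda^{-1})\big),\qquad w,w'\in F.
\]
Fixing $w'$, we find that
\[
k(z,w)=\alpha(z)\beta(w)\big(1+O(\lambda^{-1})\big)\quad\text{on }E\times F,
\]
with $\alpha$ and $\beta$ continuous. If $k$ is rational, then $\beta$ is an integer power of $w-w_0$, with exponent at most $N$ in modulus.

Let $X$ and $Y$ be finite unions of squares with closures in $E$ and $F$. Consider the integral operators on $X\times Y$ with kernels $K$ and $K_0=\alpha\beta\,a^*b$. The second has rank at most $N$, and it attains its norm at a function $f=\mathbf{1}_Y\bar\beta\,b^*e$. Hence
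\[
N^{-1/2}\|K_0\|_{HS}\leq\frac{\|K_0f\|}{\|f\|}\leq\frac{\|Kf\|}{\|f\|}+C\lambda^{-1}\|K_0\|_{HS}.
\]
For $\lambda$ large this gives $\|K\|_{HS}\lesssim\|Kf\|/\|f\|\leq\mathfrak{N}$, where the last step uses the density of the test functions. Exhausting $E$ and $F$, we obtain $\sqrt{\mathcal{A}_2}\lesssim\mathfrak{N}$.

For finitely supported measures we may take $Y\supset F\cap\operatorname{supp}\sigma$. Then $f$ is elementary, and Theorem \ref{finite} follows.

\section{Paraproducts with tails}

In this section and the next we work in $\R^n$. Cubes are half open, and $\pi^pI$ is the $p$-th dyadic ancestor of $I$.

\subsection{An embedding lemma}

Consider a finite rooted tree. At each vertex $v$ we are given a Hilbert space $V_v$ of dimension at most $d_0$, a linear map $\Lambda_v$ from $V_v$ into some Hilbert space, and a linear map $U_v$ from $V_v$ into the orthogonal sum of the spaces $V_{v'}$ over the children $v'$ of $v$. A \emph{trajectory} is a family $x_v\in V_v$ satisfying
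\[
(x_{v'})_{v'}=U_vx_v+\xi_v,\qquad\text{where}\quad\|U_vy+\xi_v\|^2\leq\|y\|^2+\varepsilon_v^2\quad\text{for all }y\in V_v .
\]
The \emph{free trajectory} starting from $y\in V_v$ is defined on $v$ and its descendants by the same recursion with all $\xi=0$.

\begin{lemma}\label{embedding}
Suppose that every free trajectory, starting from any $y$ at any vertex, satisfies $\sum\|\Lambda_vx_v\|^2\leq\|y\|^2$. Then every trajectory satisfies
\[
\sum_v\|\Lambda_vx_v\|^2\leq C(d_0)\Big(\|x_{\mathrm{root}}\|^2+\sum_v\varepsilon_v^2\Big).
\]
\end{lemma}

\begin{proof}
Write the sum along the free trajectory from $y\in V_v$ as $\langle O_vy,y\rangle$. Then $0\leq O_v\leq1$ and $O_v=\Lambda_v^*\Lambda_v+U_v^*(\bigoplus O_{v'})U_v$. For $t>0$ put
\[
\beta_v=\min_y\big(\|x_v-y\|^2+t\langle O_vy,y\rangle\big).
\]
The minimum is attained at $y_v(t)=(1+tO_v)^{-1}x_v$. Using $U_vy_v(t)$ as a competitor at the children, we get
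\[
\sum_{v'}\beta_{v'}\leq\beta_v+\varepsilon_v^2-t\|\Lambda_vy_v(t)\|^2 .
\]
Summation gives $t\sum_v\|\Lambda_vy_v(t)\|^2\leq\|x_{\mathrm{root}}\|^2+\sum_v\varepsilon_v^2$.

By Cramer's rule, $\det(1+tO_v)\,y_v(t)$ is a polynomial in $t$ of degree less than $d_0$, and its value at $0$ is $x_v$. The determinant is at most $(1+t)^{d_0}$. By Lagrange interpolation, $x_v$ is a linear combination of $y_v(1),\dots,y_v(d_0)$ with coefficients bounded in terms of $d_0$. The lemma follows.
\end{proof}

\subsection{Statement of the paraproduct estimate}

Let $\D$ be the dyadic subcubes of a cube $Q_0$, and let $\D_j$ be generation $j$. Let $b\in L^2(Q_0,\sigma)$ be a matrix function with $m$ rows. Let $\mathcal{U}\subset L^2(Q_0,\sigma)$ be a space of dimension at most $d_0$ that contains all the functions $b^*e$ with $e\in\C^m$. Denote by $\E_j$ the orthogonal projection onto $\bigoplus_{I\in\D_j}\mathbf{1}_I\mathcal{U}$.

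Fix $0<\theta\leq2^{-n-1}$, and for $I\in\D_j$ put
\[
G_I=\int_Ibb^*d\sigma,\qquad H_I=\sum_{p=0}^j\theta^pG_{\pi^pI}.
\]
Replacing $\C^m$ by the range of $G_{Q_0}$, we may assume that every $H_I$ is invertible. Write
\[
|e|_I=|H_I^{1/2}e|,\qquad|e|_{I,*}=|H_I^{-1/2}e| .
\]
If $\pi^pI=Q$, then $H_I=\sum_{i<p}\theta^iG_{\pi^iI}+\theta^pH_Q$. Therefore
\begin{equation}\label{H}
\theta^pH_{\pi^pI}\leq H_I,\qquad\sum_{I:\ \pi^pI=Q}H_I\leq2G_Q+2^{-p}H_Q\leq3H_Q .
\end{equation}

We measure the effect of a function outside a cube $L$ by the seminorm
\[
[h]_L=\sup_\psi\Big|\int_L\psi\,bh\,d\sigma\Big|_{L,*},
\]
where $\psi$ runs over scalar functions with $|\psi|\leq1$ and Lipschitz constant at most $1/\ell(L)$. Since $\|\mathbf{1}_Lb^*e\|\leq|e|_L$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\Big|\int_Lbh\,d\sigma\Big|_{L,*}\leq\|\mathbf{1}_Lh\|,\qquad[b^*e]_L\leq|e|_L .
\end{equation}
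For $I,L\in\D_j$, let $p(I,L)$ be the least $p$ with $\pi^pI=\pi^pL$.

\begin{proposition}\label{para}
For $I\in\D_j$ with $j\leq j_1$, let $B_I$ be a linear map from the range of $\E_j$ into a Hilbert space. Put $B_I=0$ in later generations. Suppose that for all $u\in\mathcal{U}$,
\begin{align}
\sum_{I\subset Q}\|B_I(\mathbf{1}_Qu)\|^2&\leq\|\mathbf{1}_Qu\|^2,&&Q\in\D,\label{T}\\
\|B_I(\mathbf{1}_Lu)\|&\leq\theta^{2p(I,L)}[u]_L,&&I,L\in\D_j,\ I\neq L.\label{D}
\end{align}
Then for all $f\in L^2(Q_0,\sigma)$,
\[
\sum_j\sum_{I\in\D_j}\|B_I\E_jf\|^2\leq C(n,\theta,d_0)\|f\|^2 .
\]
\end{proposition}

We will split $\E_jf$ into a slowly varying part $b^*c_I$ and a remainder whose seminorms are square summable. In the rest of this section constants depend on $n$, $\theta$ and $d_0$.

\subsection{The slowly varying part}

\begin{lemma}\label{slow}
Let $A_I$ be linear maps on $\C^m$, vanishing after generation $j_1$, such that $\sum_{I\subset Q}\|A_Ie\|^2\leq|e|_Q^2$ for all $Q$ and $e$. Suppose that $f\in L^2(Q_0,\sigma)$, $c_I\in\C^m$ and $d_I\geq0$ satisfy
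\begin{equation}\label{cd}
|c_I-c_{\pi I}|_I\leq d_I\quad(I\neq Q_0),\qquad\Big|\int_Ib(f-b^*c_I)\,d\sigma\Big|_{I,*}\leq d_I\quad(I\in\D).
\end{equation}
Then for every $Q\in\D$,
\[
\sum_{I\subset Q}\|A_Ic_I\|^2\lesssim\|f\|^2+\sum_{I\subset Q}\Big(\sum_p\theta^{p/2}d_{\pi^pI}\Big)^2 .
\]
\end{lemma}

\begin{proof}
We first realize the matrices $H_I$, up to constants, as the Gram matrices of a martingale. Put $\vartheta=2^n\theta\leq\frac12$, and define a Markov chain that moves from each generation to the preceding one. From $L\in\D_{j+1}$, choose $p\geq0$ with probability $(1-\vartheta)\vartheta^p$, and move to a uniformly chosen cube of $\D_j$ inside $\pi^{p+1}L$. Ancestors beyond $Q_0$ are interpreted as $Q_0$. Let $q(I,L)$ be the probability that the chain started at $L$ visits $I$.

Suppose that $L\in\D_{j+i}$ with $i\geq1$, and let $p_l$ be the integer chosen on arrival at generation $j+l$. Put $p=\max_{0\leq l<i}(p_l-l)$. Given the $p_l$, the cube reached in $\D_j$ is uniformly distributed inside the ancestor of $L$ of generation $\max(j-p,0)$. The probability that $p$ takes a given value $p'$ lies between $(1-\vartheta)\vartheta^{p'}\prod_{l\geq1}(1-\vartheta^{l+1})$ and $\vartheta^{p'}$. Hence, for $I\in\D_j$,
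\begin{equation}\label{q}
q(I,L)=\sum_{p=0}^jw_p\mathbf{1}_{\{L\subset\pi^pI\}},\qquad w_p\approx\theta^p,
\end{equation}
where $w_p$ depends only on $p,i,j$.

For $I$ of generation at most $j_1$, let $\phi_I(y)=q(I,L)$, where $y\in L\in\D_{j_1+1}$. Then $H_I'=\int\phi_Ibb^*d\sigma$ is comparable to $H_I$. Put $v_I=(H'_I)^{-1}\int\phi_Ibf\,d\sigma$. We claim that
\begin{equation}\label{v}
\sum_I\|A_Iv_I\|^2\lesssim\|f\|^2 .
\end{equation}

To see this, apply Lemma \ref{embedding} to the tree of sequences $\gamma=(I_0,\dots,I_j)$ with $I_l\in\D_l$ and $j\leq j_1$. Put
\[
q_\gamma=\prod_{l<j}q(I_l,I_{l+1}),\qquad\phi_\gamma=q_\gamma\phi_{I_j}.
\]
For $j<j_1$, the Markov property shows that $\phi_\gamma$ is the sum of the $\phi_{\gamma'}$ over the children $\gamma'$ of $\gamma$. Let $V_\gamma$ be the space $\{b^*e\}$ in $L^2(\phi_\gamma\sigma)$, let $U_\gamma$ be the isometry that copies a function to each child, and let $\Lambda_\gamma(b^*e)=q_\gamma^{1/2}A_{I_j}e$.

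The orthogonal projections $x_\gamma=b^*v_{I_j}$ of $f$ form a trajectory. Its increments $\xi_\gamma$ are orthogonal to the range of $U_\gamma$, and $\|x_{\mathrm{root}}\|^2+\sum\|\xi_\gamma\|^2\leq\|f\|^2$. Now let $\gamma$ end at $I\in\D_j$. By (\ref{q}) and (\ref{H}), the sum along the free trajectory from $b^*e$ is
\begin{align*}
q_\gamma\sum_Lq(I,L)\|A_Le\|^2&\lesssim q_\gamma\sum_p\theta^p\sum_{I'\in\D_j,\ I'\subset\pi^pI}|e|_{I'}^2\\
&\leq q_\gamma\sum_p\theta^p\big\langle(2G_{\pi^pI}+2^{-p}H_{\pi^pI})e,e\big\rangle\lesssim q_\gamma|e|_I^2 .
\end{align*}
The right side is comparable to $\|b^*e\|_{V_\gamma}^2$. Finally, the numbers $q_\gamma$ for the sequences ending at a given cube add up to $1$. This proves (\ref{v}).

It remains to compare $v_I$ with $c_I$. Write $\phi_I=\sum_pw_p\mathbf{1}_{\pi^pI}$ and $S_i=\sum_{p>i}w_pG_{\pi^pI}$. Summation by parts gives
\[
H_I'(v_I-c_I)=\sum_pw_p\int_{\pi^pI}b(f-b^*c_{\pi^pI})\,d\sigma-\sum_iS_i(c_{\pi^iI}-c_{\pi^{i+1}I}).
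\]
We have $|e|_{I,*}\leq\theta^{-p/2}|e|_{\pi^pI,*}$. We also have $S_i\lesssim\theta^iH_{\pi^iI}\leq H_I$, so that
\[
|S_ie|_{I,*}\lesssim\langle S_ie,e\rangle^{1/2}\lesssim\theta^{i/2}|e|_{\pi^iI}.
\]
Thus $|v_I-c_I|_I\lesssim\sum_p\theta^{p/2}d_{\pi^pI}$. Since $\|A_Ie\|\leq|e|_I$, the lemma follows from (\ref{v}).
\end{proof}

\subsection{Damping and the proof of Proposition \ref{para}}

Fix $Q\in\D_{j_0}$ and a function $f$ supported in $Q$. Put $c_I=0$ unless $I\subsetneq Q$. For $I\subsetneq Q$ define recursively
\[
c_I=c_{\pi I}+H_I^{-1}\int_Ib(f-b^*c_{\pi I})\,d\sigma .
\]
For $j\geq j_0$ let $r_j=\E_jf-\sum_{I\in\D_j}\mathbf{1}_Ib^*c_I$. In the first three steps we prove that
\begin{equation}\label{compare}
\sum_{j\geq j_0}\ \sum_{I\in\D_j,\ I\subset Q}\|B_I\E_jf-B_I(\mathbf{1}_Ir_j)\|^2\lesssim\|f\|^2 .
\end{equation}

\emph{Step 1: the increments.} Let $C_jh=\sum_{I\in\D_j}\mathbf{1}_Ib^*H_I^{-1}\int_Ibh\,d\sigma$. Then $0\leq C_j\leq1$ by (\ref{CS}), and $C_j=\E_jC_j\E_j$. The recursion says that
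\begin{equation}\label{damp}
r_{j+1}=(1-C_{j+1})h_{j+1},\qquad h_{j+1}=r_j+(\E_{j+1}-\E_j)f .
\end{equation}
The two summands of $h_{j+1}$ are orthogonal. Put $\gamma_I=|c_I-c_{\pi I}|_I$, which vanishes unless $I\subsetneq Q$. Then $\langle C_jh_j,h_j\rangle=\sum_{I\in\D_j}\gamma_I^2$. For an operator $0\leq C\leq1$ we have $(1-C)^2\leq1-C$ and $C^2\leq C$. Telescoping therefore gives
\begin{equation}\label{energy}
\sum_I\gamma_I^2\leq\|f\|^2,\qquad\|r_j\|\leq\|f\|,\qquad\sum_j\|r_{j+1}-r_j\|^2\leq4\|f\|^2 .
\end{equation}
For $I\in\D_j$ with $I\subsetneq Q$,
\[
\int_Ibr_j\,d\sigma=\int_Ib(f-b^*c_I)\,d\sigma=(H_I-G_I)(c_I-c_{\pi I}).
\]
Hence (\ref{cd}) holds with $d_I=\|f\|$ for $I\supset Q$, and with $d_I=\gamma_I$ for all other $I$.

\emph{Step 2: the seminorms of the remainder.} Let $L\in\D_j$ with $j\geq j_0$, and let $\psi$ be as in the definition of $[\,\cdot\,]_L$. Let $\psi_i$ be constant on each cube of $\D_i$ in $L$, and equal to the value of $\psi$ at its center. Since $\int_L(\psi-\psi_i)br_i\,d\sigma\to0$, telescoping gives
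\[
\int_L\psi br_j=\int_L\psi_jbr_j+\sum_{i\geq j}\int_L(\psi_{i+1}-\psi_i)br_{i+1}+\sum_{i\geq j}\int_L(\psi-\psi_i)b(r_i-r_{i+1}).
\]
By (\ref{H}) and duality, $|\sum e_{L'}|^2_{L,*}\leq3\sum|e_{L'}|^2_{L',*}$ when $L'$ runs over the subcubes of $L$ of one generation. Using this for the first two terms and (\ref{CS}) for the third, we get
\[
[r_j]_L\lesssim\sum_{i\geq j}2^{j-i}\Big(\sum_{L'\in\D_i,\ L'\subset L}d_{L'}^2+\|\mathbf{1}_L(r_{i+1}-r_i)\|^2\Big)^{1/2}.
\]
Now (\ref{energy}) implies
\begin{equation}\label{weak}
\sum_{j\geq j_0}\sum_{L\in\D_j}[r_j]_L^2\lesssim\|f\|^2 .
\end{equation}

\emph{Step 3: proof of (\ref{compare}).} Put $A_Ie=B_I(\mathbf{1}_{Q_0}b^*e)$. For $I\in\D_j$,
\begin{equation}\label{split}
B_I\E_jf-B_I(\mathbf{1}_Ir_j)=A_Ic_I+\sum_{L\in\D_j,\ L\neq I}B_I\big(\mathbf{1}_L(r_j+b^*(c_L-c_I))\big).
\end{equation}
If $p(I,L)=p$, then (\ref{H}) gives $|c_L-c_I|_L\lesssim\theta^{-p/2}\sum_{i<p}(\gamma_{\pi^iI}+\gamma_{\pi^iL})$. Each $I$ has at most $2^{np}$ such partners $L$, and $\sum_I\gamma_{\pi^iI}^2\leq2^{ni}\|f\|^2$. By (\ref{D}), (\ref{CS}) and (\ref{weak}), the terms with a given $p$ in (\ref{split}) contribute at most $Cp(2^n\theta)^{3p/2}\|f\|$ to the $\ell^2$ norm over $I$. This is summable in $p$.

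For the term $A_Ic_I$ we check the hypothesis of Lemma \ref{slow}, up to a constant. Let $Q'\in\D$ and $\pi^iI=Q'$. By (\ref{D}) and (\ref{H}),
\[
\|B_I(\mathbf{1}_{Q_0\setminus Q'}b^*e)\|\lesssim\sum_{p>i}2^{np}\theta^{3p/2}|e|_{Q'}\lesssim(2^n\theta^{3/2})^i|e|_{Q'} .
\]
There are $2^{ni}$ such cubes $I$. Together with (\ref{T}), this gives $\sum_{I\subset Q'}\|A_Ie\|^2\lesssim|e|_{Q'}^2$. Finally, if $\pi^iI=Q$, then
\[
\sum_p\theta^{p/2}d_{\pi^pI}\lesssim\sum_{p<i}\theta^{p/2}\gamma_{\pi^pI}+\theta^{i/2}\|f\| .
\]
The squares of these numbers have sum at most $C\|f\|^2$ over $I\subset Q$, because $2^n\theta\leq\frac12$. Lemma \ref{slow} completes the proof of (\ref{compare}).

\emph{Step 4: the remainder.} Apply Lemma \ref{embedding} to the cubes of generation at most $j_1$. For $I\in\D_j$ take
\[
V_I=\mathbf{1}_I\mathcal{U},\qquad U_I=1-C_{j+1},\qquad\Lambda_I=B_I .
\]
By (\ref{damp}), the free trajectory from $\mathbf{1}_Qu$ is the family $\mathbf{1}_Ir_j$ constructed above from $Q$ and $f=\mathbf{1}_Qu$. For this $f$ we have $\E_jf=f$ when $j\geq j_0$. So (\ref{T}) and (\ref{compare}) give the hypothesis of the lemma, up to a constant.

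For general $f$ take $Q=Q_0$. Then $\mathbf{1}_Ir_j$ is a trajectory with $\varepsilon_I=\|\mathbf{1}_I(\E_{j+1}-\E_j)f\|$. Hence $\sum\|B_I(\mathbf{1}_Ir_j)\|^2\lesssim\|f\|^2$, and one more use of (\ref{compare}) proves the proposition. \qed

\section{One biLipschitz graph and the NTV splitting}

Let $s_0$ be a positive integer and $0\leq s\leq s_0$. Put
\[
\theta=2^{-(n+2s_0+1)},\qquad\kappa_1=5(n+2s_0+1).
\]
Let $\Phi:\R^n\to\R^n$ be a biLipschitz homeomorphism, and put $\rho(x,y)=|\Phi(x)-y|$. Let $X,Y$ be dyadic cubes of side $t$, and let $\delta\leq t$ be a power of $2$. A \emph{$\delta$-cube} is a dyadic cube of side $\delta$.

Let $\sigma$ and $\omega$ be finite measures on $5Y$ and $5X$ respectively, and let $b$ and $a$ be square integrable matrix functions with $m$ rows. Put
\[
\mathcal{U}_\sigma=\{b^*p:\deg p<\kappa_1\},\qquad\mathcal{U}_\omega=\{a^*p:\deg p<\kappa_1\}.
\]
Let $\mathcal{H}\supset\mathcal{U}_\sigma$ and $\mathcal{H}'\supset\mathcal{U}_\omega$ be finite dimensional subspaces of $L^2(\sigma)$ and $L^2(\omega)$ that are stable under multiplication by indicators of $\delta$-cubes. For a linear map $T:\mathcal{H}\to\mathcal{H}'$ write $\mathfrak{N}(X',Y')=\|\mathbf{1}_{X'}T\mathbf{1}_{Y'}\|$.

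\begin{proposition}\label{graph}
Assume the following on $5X\times5Y$.
\begin{enumerate}
\item[(a)] The map $T$ is given by the kernel $k\,a^*b$ on each product $J\times I$ of $\delta$-cubes with $\dist(\Phi(J),I)>\delta$. Where $\rho>\delta$, we have $|\nabla_x^i\nabla_y^jk|\leq\rho^{-s-i-j}$ for $i,j\leq\kappa_1$.
\item[(b)] For every ball $B$ of radius $R\geq\delta$,
\[
\iint_{\Phi^{-1}(B)\times B}|a^*b|^2d\omega\,d\sigma\leq\mathsf{A}^2R^{2s}.
\]
\item[(c)] For every cube $Q$ that is a union of $\delta$-cubes and every $u\in\mathcal{U}_\sigma$, we have $\|T(\mathbf{1}_Qu)\|\leq\mathsf{A}\|\mathbf{1}_Qu\|$. The same holds for $T^*$ and $\mathcal{U}_\omega$.
\item[(d)] For all $\delta$-cubes $J$ and $I$, we have $\mathfrak{N}(J,I)\leq\mathsf{A}$.
\end{enumerate}
Then $\mathfrak{N}(X,Y)\leq C\mathsf{A}$, where $C$ depends only on $n,m,s_0$ and the biLipschitz constant of $\Phi$.
\end{proposition}

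\begin{proof}
Put $\eta=\frac12 6^{-2n}$. It is enough to prove that
\begin{equation}\label{absorb}
\mathfrak{N}(X',Y')\leq C\mathsf{A}+\eta\,\mathfrak{N}(3X',3Y')
\end{equation}
for dyadic cubes of equal side greater than $\delta$ with $5X'\subset5X$ and $5Y'\subset5Y$. Indeed, $3X'\times3Y'$ is a union of $6^{2n}$ pairs of half the side, and these satisfy the same inclusions. So (\ref{absorb}) can be iterated down to side $\delta$, where (d) applies. By scaling we may assume that $X'$ and $Y'$ have side $1$ and that $\delta=2^{-j_*}$.

\emph{Random grids.} Translate the standard dyadic grid by two independent vectors, each uniformly distributed in $\delta\mathbb{Z}^n\cap[0,1)^n$. This gives a grid $\D$ for $\sigma$ and a grid $\D'$ for $\omega$. We expand functions only on the unit cubes of these grids that meet $Y'$, respectively $X'$. These cubes lie in $3Y'$ and $3X'$.

For $j\leq j_*$ let $\E_j$ be the projection onto functions that agree with an element of $\mathcal{U}_\sigma$ on each cube of side $2^{-j}$. Let $\E_{j_*+1}$ be the projection onto $\mathcal{H}$. For $I\in\D_j$ put $\Delta_I=\mathbf{1}_I(\E_{j+1}-\E_j)$. Define $\Delta_J$ for $J\in\D'$ in the same way.

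Let $\mathbf{r}$ be a large integer. Call $J\in\D'$ \emph{good} if
\[
\dist(\Phi(J),\partial I)\geq\sqrt{\ell(J)\ell(I)}\quad\text{for all }I\in\D\text{ with }2^{\mathbf{r}}\ell(J)\leq\ell(I)\leq1 .
\]
Define goodness in $\D$ symmetrically, using $\Phi^{-1}$. Given its own grid, a cube is bad with probability at most $C\sum_{i\geq\mathbf{r}}2^{-i/2}$.

Take unit vectors $f$ and $g$ supported in $Y'$ and $X'$. Write $f=\E_0f+f_{\mathrm{good}}+f_{\mathrm{bad}}$, and likewise for $g$. If $\mathbf{r}$ is large enough, some pair of grids has $\|f_{\mathrm{bad}}\|+\|g_{\mathrm{bad}}\|\leq\eta$, and we fix such a pair. The terms of $\langle Tf,g\rangle$ that contain $\E_0f$ or $\E_0g$ are bounded by (c). The other terms that contain a bad part give the last term of (\ref{absorb}). So from now on $f$ and $g$ denote the good parts.

\emph{Taylor remainders.} Let $h\in\mathcal{H}$ be supported in a union of $\delta$-cubes at distance $R\geq2\ell(J)$ from $\Phi(J)$. Since $\Delta_J$ annihilates $\mathcal{U}_\omega$,
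\begin{equation}\label{Taylor}
\Delta_JTh=\Delta_J\Big(a^*\int R_J(\cdot,y)\,b(y)h(y)\,d\sigma(y)\Big),
\end{equation}
where $R_J(\cdot,y)$ is $k(\cdot,y)$ minus its Taylor polynomial of degree $\kappa_1-1$ at the center of $J$. For $x\in J$ and $i=0,1$,
\[
|\nabla_y^iR_J(x,y)|\lesssim\ell(J)^{\kappa_1}\dist(y,\Phi(J))^{-s-\kappa_1-i}.
\]
Applying (b) on dyadic shells, we obtain
\begin{equation}\label{far}
\|\Delta_JTh\|\lesssim\mathsf{A}\,(\ell(J)/R)^{\kappa_1}\|h\| .
\end{equation}

\emph{Cubes of comparable size.} We always have $\|\Delta_JT\Delta_I\|\lesssim\mathsf{A}$. This follows from (c) if one of the cubes has side greater than $\delta$, and from (d) otherwise. Since $\kappa_1>n$, estimate (\ref{far}) and Schur's test bound the sum over all pairs whose generations differ by at most $\mathbf{r}$.

\emph{The form below the diagonal.} The two remaining forms are symmetric. One of them is the sum of the terms $\langle T\E_jf,\Delta_Jg\rangle$ over $j\geq0$ and good $J\in\D'_{j+\mathbf{r}}$. It is therefore enough to show, for each of the at most $2^n$ unit cubes $Q_0$ that carry $f$, that
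\[
\sum_j\ \sum_{J\in\D'_{j+\mathbf{r}}\ \mathrm{good}}\|\Delta_JT(\mathbf{1}_{Q_0}\E_jf)\|^2\lesssim\mathsf{A}^2\|f\|^2 .
\]
For each such $J$, the connected set $\Phi(J)$ lies in one cube $I\in\D_j$. If $I\not\subset Q_0$, then $\dist(\Phi(J),Q_0)\geq\sqrt{\ell(J)}$. These terms are summable by (\ref{far}), because $\sum_J\ell(J)^{\kappa_1}\lesssim1$.

For $I\subset Q_0$ of generation $j$, put $B_I=\sum_J\Delta_JT$, the sum being over good $J\in\D'_{j+\mathbf{r}}$ with $\Phi(J)\subset I$. We apply Proposition \ref{para} to $B_I/(C\mathsf{A})$. Condition (\ref{T}) follows from (c) and Bessel's inequality.

To check (\ref{D}), let $p=p(I,L)\geq1$. Then $L$ lies outside $\pi^{p-1}I$, so goodness gives $\dist(\Phi(J),L)\geq2^{(\mathbf{r}+p-1)/2}\ell(J)$. Hence, on $J\times L$,
\[
|R_J|+\ell(L)|\nabla_yR_J|\lesssim2^{-\kappa_1p/2}\ell(I)^{-s}=\theta^{5p/2}\ell(I)^{-s}.
\]
By (\ref{Taylor}) and the definition of $[u]_L$,
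\[
\|B_I(\mathbf{1}_Lu)\|^2\lesssim\theta^{5p}\ell(I)^{-2s}[u]_L^2\int_{\Phi^{-1}(I)}\tr(a^*H_La)\,d\omega .
\]
By (\ref{H}) we have $H_L\leq3\theta^{-p}H_I$. Also (b) gives
\[
\int_{\Phi^{-1}(I)}\tr(a^*H_Ia)\,d\omega=\sum_i\theta^i\iint_{\Phi^{-1}(I)\times\pi^iI}|a^*b|^2d\omega\,d\sigma\lesssim\mathsf{A}^2\ell(I)^{2s},
\]
since $2^{2s}\theta\leq\frac12$. This proves (\ref{D}), and with it (\ref{absorb}).
\end{proof}

\section{Proof of Theorem \ref{main}: the local estimate}

We return to the plane and prove part (1). We may assume that $C_{CZ}=1$. Put
\[
\mathcal{N}=\sqrt{\mathcal{A}_2}+\mathfrak{T}+\mathfrak{T}^* .
\]
The following diagram shows the decomposition, with the bound for each piece beneath it.
\[
\begin{array}{ccccc}
\langle Tf,g\rangle&&&&\\
\downarrow&&&&\\
\text{special points}&+&\text{tubes about }Z&+&\text{off the tubes}\\
\fbox{$\mathfrak{T}+\mathfrak{T}^*$}&&\fbox{$\mathcal{N}$}&&\fbox{$\sqrt{\mathcal{A}_2}$}
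\end{array}
\]

\subsection{Inserting a numerator}

Write $P^{N+2}=\sum_ip_i(z)w^i$. Replace $a$ and $b$ by the block columns $(\overline{p_i}\,a)_i$ and $(w^ib)_i$. Replace $k$ by $k/P^{N+2}$, and $M$ by $M/|P|^{N+2}$. This multiplies $a^*b$ by $P^{N+2}$, so it changes neither $K$ nor $\mathcal{A}_2$. By the Leibniz rule the new $k$ is standard for the new $M$, with $C_{CZ}\lesssim1$. We have arranged that
\begin{equation}\label{numerator}
a^*b=0\ \text{ on }Z,\qquad-2N-2\leq e_i\leq-2 .
\end{equation}

Let $\kappa_1$ be as in Section 5 with $n=2$ and $s_0=N(2N+2)$, and set
\[
\kappa=\kappa_1+N(N+2).
\]
We keep the original test functions and the original spaces $\mathcal{S}_\sigma,\mathcal{S}_\omega$. For the new $b$, each function $\mathbf{1}_Qb^*p$ with $\deg p<\kappa_1$ is one of the original test functions. The same is true for $a$.

\subsection{Branches and Whitney squares}

By B\'ezout's theorem there is a nonempty set $S\subset\C$ of at most $C$ points, off which the following holds. The leading coefficient of $P$ in $w$ does not vanish. The distinct roots $\varphi_1(z),\dots,\varphi_\nu(z)$ of $P(z,\cdot)$ are locally holomorphic and remain distinct. Each root is either constant or has nonvanishing derivative. Then
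\[
M(z,w)=M_0(z)\prod_{j=1}^\nu|w-\varphi_j(z)|^{-s_j},\qquad s_j\geq2,\quad\sum_js_j\leq s_0,
\]
where $M_0$ is a product of powers of the moduli of the leading coefficients of the $P_i$.

\begin{lemma}\label{Harnack}
Let $\psi$ be one of these leading coefficients, a difference $\varphi_i-\varphi_j$ with $i\neq j$, or the derivative of a nonconstant root. Then
\[
|\psi'(z)|\leq C\,|\psi(z)|/\dist(z,S).
\]
\end{lemma}

\begin{proof}
On the disc $B(z,\dist(z,S))$ we can write $\psi=e^h$ with $h$ holomorphic. The function $\psi$ is algebraic of bounded degree, so it is either constant or takes each value at most $C$ times. By Bloch's theorem, the image of $h$ contains a disc of radius $c\,|h'(z)|\dist(z,S)$. A large disc contains many points that are congruent modulo $2\pi i$. So this radius is bounded.
\end{proof}

Let $\mathcal{W}$ consist of the maximal dyadic squares with $\ell(Q)\leq\varepsilon\dist(Q,S)$, and let $z_Q$ denote the center of $Q$. We fix $\varepsilon$ so small that every $\psi$ in Lemma \ref{Harnack} satisfies
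\begin{equation}\label{flat}
|\psi'|\leq10^{-6}|\psi|/\ell(Q),\qquad|\psi/\psi(z_Q)-1|\leq10^{-2}\qquad\text{on }B(z_Q,100\,\ell(Q)).
\end{equation}

For each nonconstant root put $\rho_j=|\varphi_j'(z_Q)|\ell(Q)$. Take the dyadic squares with side in $(\rho_j/2,\rho_j]$ that meet the closure of $B(\varphi_j(z_Q),10\rho_j)$, and call them the \emph{tube squares} of $Q$. Let $U_Q$ be the union of all the tube squares of $Q$. There are at most $C$ of them. Moreover,
\begin{equation}\label{overlap}
\sum_{Q\in\mathcal{W}}\mathbf{1}_{U_Q}\leq C .
\end{equation}
Indeed, if $w\in U_Q$, then (\ref{flat}) and Rouch\'e's theorem give $w=\varphi_j(z)$ for some nonconstant root and some $z\in B(z_Q,20\,\ell(Q))$. For a given $w$ there are at most $N$ such points $z$, and each of them lies in at most $C$ of these discs.

\subsection{Induction on clusters}

For squares $X$ and $Y$, let $\mathfrak{N}(X,Y)$ be the norm of the form $\langle Tf,g\rangle$ restricted to $f$ supported in $Y$ and $g$ supported in $X$.

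\begin{proposition}\label{local}
If $Q\in\mathcal{W}$ and $Y_0$ is a tube square of $Q$, then $\mathfrak{N}(Q,Y_0)\lesssim\mathcal{N}$.
\end{proposition}

\begin{proof}
Suppose that $Y_0$ belongs to $\varphi_1$. After dilating each variable by a power of $2$, we may assume that $Q$ and $Y_0$ have side $1$ and that $1\leq|\varphi_1'(z_Q)|<2$. Then $|w-\varphi_1(z)|\leq100$ on $20Q\times20Y_0$.

Call a root $\varphi_i$ \emph{close} if $|\varphi_i(z_Q)-\varphi_1(z_Q)|\leq10^3$. For a root that is not close, (\ref{flat}) shows that $|w-\varphi_i(z)|$ is comparable to a constant on $20Q\times20Y_0$. For a close root, (\ref{flat}) gives $|\varphi_i'-\varphi_1'(z_Q)|\leq0.03$ on $20Q$. Thus a close root is an affine map plus a map with small Lipschitz constant, and it extends from $20Q$ to a $3$-biLipschitz homeomorphism of the plane.

Consider dyadic squares $X,Y$ of equal side $t\leq1$, with centers $z_X,w_Y$, such that $20X\subset20Q$ and $20Y\subset20Y_0$. Their \emph{cluster} is
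\[
\mathcal{J}=\mathcal{J}(X,Y)=\{i\text{ close}:\ |\varphi_i(z_X)-w_Y|\leq100t\}.
\]
We prove that $\mathfrak{N}(X,Y)\lesssim\mathcal{N}$ by induction on $\#\mathcal{J}$, which is at most $N$.

For close $i$, the function $w-\varphi_i(z)$ stays within $17t$ of its central value on $6X\times6Y$. So there is a constant $M_*>0$ such that, on this set,
\[
M\approx M_*\prod_{i\in\mathcal{J}}|w-\varphi_i(z)|^{-s_i}.
\]
Let $\mu(z,w)$ be the least of $t$ and the numbers $|w-\varphi_i(z)|$ with $i\in\mathcal{J}$. If $(z,w)\in(5X\times5Y)\setminus Z$, then the bidisc of radii $\mu/8$ about this point misses $Z$.

If $\mathcal{J}$ is empty, then $X\times Y$ is covered by at most $C$ admissible products of punctured discs, and the Hilbert--Schmidt bound gives the claim.

Otherwise fix $i_0\in\mathcal{J}$, and let $\Phi$ be the extension of $\varphi_{i_0}$. Put
\[
s=\sum_{i\in\mathcal{J}}s_i,\qquad D=\max_{i\in\mathcal{J}}|\varphi_i(z_X)-\varphi_{i_0}(z_X)| .
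\]
Given $f\in\mathcal{S}_\sigma$ and $g\in\mathcal{S}_\omega$ supported in $Y$ and $X$, choose a dyadic scale $\delta'$ so small that both are sums of test functions on dyadic squares of side $\delta'$. Let $\mathcal{H}$ and $\mathcal{H}'$ be the spans of all such test functions in $5Y$ and $5X$, and compress $T$ to these spaces.

If $\#\mathcal{J}=1$, put $\delta=\delta'$. If $\#\mathcal{J}>1$, let $\delta$ be the smaller of $t$ and the power of $2$ in $[4D,8D)$, and take $\delta'\leq\delta$. We verify the hypotheses of Proposition \ref{graph} with $\mathsf{A}=C\mathcal{N}$, after moving a factor $CM_*$ from $k$ to $a$.

\emph{Conditions (c) and (d).} Condition (c) follows from the testing conditions, and so does (d) when $\#\mathcal{J}=1$. When $\#\mathcal{J}>1$, split each pair of $\delta$-squares in $5X\times5Y$ into pairs $X',Y'$ of side $t'=2^{-13}\delta$. Then $20X'\subset20X$ and $20Y'\subset20Y$. Also $\mathcal{J}(X',Y')\subset\mathcal{J}$, because $100t'+17t\leq100t$. By (\ref{flat}), the two roots that realize $D$ differ by more than $D/2>200t'$ at $z_{X'}$, so they do not both belong to $\mathcal{J}(X',Y')$. The induction hypothesis now gives (d).

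If $\delta=t$, then (d) is already the claim. So we may assume that $\delta\geq4D$.

\emph{Condition (a).} By (\ref{flat}) we have $|\varphi_i-\Phi|\leq2D$ on $6X$ for $i\in\mathcal{J}$. So where $\rho>\delta$, all the numbers $|w-\varphi_i(z)|$ with $i\in\mathcal{J}$ are comparable to $\rho$. Since $\rho\leq117t$, so is $\mu$. Hence $M\approx M_*\rho^{-s}$ there, and (\ref{standard}) gives (a).

\emph{Condition (b).} Let $B$ be a disc of radius $R\geq\delta$. For dyadic $\tau\lesssim R$, consider the part of $(\Phi^{-1}(B)\times B)\cap(5X\times5Y)$ where $\tau<\mu\leq2\tau$. There every factor $|w-\varphi_i(z)|$ with $i\in\mathcal{J}$ is at most $CR$, and one of them is at most $C\tau$. So this part is covered by at most $C(R/\tau)^2$ admissible products of punctured discs of radius $\tau/32$. Since $s_i\geq2$, we also have $M_*/M\lesssim R^s(\tau/R)^2$ on it. The curve $Z$ contributes nothing, by (\ref{numerator}). Hence the integral in (b) satisfies
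\[
M_*^2\iint|a^*b|^2d\omega\,d\sigma\lesssim\sum_{\tau\lesssim R}R^{2s}\Big(\frac\tau R\Big)^4\Big(\frac R\tau\Big)^2\mathcal{A}_2\lesssim R^{2s}\mathcal{A}_2 .
\]

Proposition \ref{graph} now gives $|\langle Tf,g\rangle|\lesssim\mathcal{N}\|f\|\|g\|$, with a constant independent of $\delta'$. This completes the induction.
\end{proof}

\section{Proof of Theorem \ref{main}: the global estimate}

\subsection{Covering by annuli}

\begin{lemma}\label{cover}
Let $\lambda\geq2$ and $0<R\leq\infty$. Let $D_1,\dots,D_l$ be closed discs with centers $c_j$ and radii $\alpha_j\geq0$. The set
\[
\{w\in B(c_1,R):\ |w-c_j|>2\alpha_j\text{ for all }j\}
\]
is covered by at most $C(l,\lambda)$ annuli $F$ such that $\lambda F\subset B(c_1,3R)$ and $\lambda F$ meets no $D_j$.
\end{lemma}

\begin{proof}
Take $w$ in the set, let $c_j$ be a nearest center, and put $t=|w-c_j|$. Then $0<t<R$, and $w$ is at distance at least $t/2$ from every disc. Let $\Sigma_j$ consist of $0$, $R$, all the radii $\alpha_i$ and all the distances $|c_i-c_j|$.

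The points for which $t$ is within a factor $8\lambda$ of some $\tau\in\Sigma_j$ are covered by boundedly many punctured discs $F$ of radius $\tau/(64\lambda^2)$. If such an $F$ contains $w$, then $\lambda F\subset B(w,t/4)$, as required.

Any other point lies in $F=\{8\lambda\tau<|\cdot-c_j|<\tau'/(8\lambda)\}$, where $\tau<\tau'$ are consecutive elements of $\Sigma_j$. Here $\lambda F\subset B(c_j,R/8)\subset B(c_1,3R)$. Note that $\alpha_i<(|c_i-c_j|+t)/2$ for every $i$. If $|c_i-c_j|\leq\tau$, this forces $\alpha_i\leq\tau$, and $D_i$ lies in the hole of $\lambda F$. If $|c_i-c_j|\geq\tau'$, then $D_i$ is at distance at least $\tau'/4$ from $c_j$, and again it misses $\lambda F$.
\end{proof}

\begin{lemma}\label{monomial}
There is $\lambda=\lambda(N)\geq4$ with the following property. Let $E$ be an annulus centered at $z_0$ with $\lambda E\cap S=\emptyset$. Then the roots can be labelled on $2E$, with the exponents $s_j$ constant, so that
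\[
|\varphi_j(z)-w_j|\approx c_j|z-z_0|^{q_j},\qquad z\in2E,
\]
for some $w_j\in\C$, some $c_j\geq0$, and some real $q_j$ with $C^{-1}\leq|q_j|\leq C$.
\end{lemma}

\begin{proof}
Over $\lambda E$ the roots are single valued functions of $\zeta$, where $\zeta^{N!}=z-z_0$. We label them using any Borel branch of $\zeta$. For a constant root take $c_j=0$ and $q_j=1$.

For a nonconstant root $\varphi$ put $\psi=\zeta\,d\varphi/d\zeta$ and $h=(\zeta/\psi)\,d\psi/d\zeta$. Over $\frac\lambda2E$ we have $\dist(z,S)\geq|z-z_0|/2$, so $|h|\leq C$ by Lemma \ref{Harnack}. The constant Laurent coefficient of $h$ is the winding number $q$ of $\psi$, and so $|q|\leq C$. Over $2E$ the other terms satisfy $|h_l\zeta^l|\leq C(\lambda/4)^{-|l|/N!}$. Integrating and exponentiating, we get
\[
\psi=c\,\zeta^q\Big(1+\sum_l\gamma_l\zeta^l\Big),\qquad\sum_l|\gamma_l\zeta^l|\leq\eta,
\]
where $\eta\to0$ as $\lambda\to\infty$. The Laurent series of $\zeta\,d\varphi/d\zeta$ has no constant term, so $q\neq0$. Integrating term by term once more gives
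\[
\varphi=w_j+c\,\zeta^q\big(q^{-1}+O(\eta)\big).
\]
For large $\lambda$ this proves the lemma, with $q_j=q/N!$.
\end{proof}

\subsection{A Hardy inequality}

\begin{lemma}\label{Hardy}
Let $\{X_i\}_{i\in\mathbb{Z}}$ and $\{Y_l\}_{l\in\mathbb{Z}}$ be two families of disjoint Borel sets. Let $a$ and $b$ be matrix functions with $m$ rows, square integrable on each $X_i$ and each $Y_l$ respectively. Let $\Gamma$ be the set of lattice points in a convex subset of $\R^2$. Suppose that
\[
\sum_{(i,l)\in\mathcal{R}}\iint_{X_i\times Y_l}|a^*b|^2d\omega\,d\sigma\leq1
\]
for every finite lattice rectangle $\mathcal{R}\subset\Gamma$. Then the positive kernel $\sum_{(i,l)\in\Gamma}\mathbf{1}_{X_i\times Y_l}|a^*b|$ defines an operator of norm at most $C(m)$.
\end{lemma}

\begin{proof}
\emph{Triangles.} First let $\Gamma=\{1\leq l\leq i\leq i_*\}$. Put
\[
V_t=\sum_{l\leq t}\int_{Y_l}bb^*d\sigma,\qquad W_t=\sum_{t\leq i\leq i_*}\int_{X_i}aa^*d\omega .
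\]
The hypothesis says that $\tr(W_tV_t)\leq1$. We use induction on $m$, the case $m=0$ being trivial.

Let $t_1=1$, and let $t_{j+1}$ be the first $t>t_j$ for which $V_t-2V_{t_j}$ is positive definite. This divides the indices into blocks $[t_j,t_{j+1})$. For $j'<j$, row block $j$ and column block $j'$ give squared Hilbert--Schmidt norm at most
\[
\tr(W_{t_j}V_{t_{j'+1}})\leq2^{-(j-j'-1)}.
\]
So the blocks off the diagonal sum to a bounded operator.

Fix a diagonal block, and put $V=V_{t_j}$. There is $\xi\neq0$ with $\langle V_t\xi,\xi\rangle\leq2\langle V\xi,\xi\rangle$ for the last $t$ in the block. Put
\[
b_1=\frac{V\xi\,\xi^*b}{\langle V\xi,\xi\rangle},
\]
or $b_1=0$ if the denominator vanishes. The integral of $b_1b_1^*$ over the block is at most $2V$. So $a^*b_1$ has Hilbert--Schmidt norm at most $\sqrt2$ on the whole diagonal block. The function $b-b_1$ takes values in $\xi^\perp$, and it satisfies the hypothesis on the block with constant $(1+\sqrt2)^2$. After projecting $a$ onto $\xi^\perp$, the induction hypothesis applies to it.

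\emph{Convex sets.} By monotone convergence we may assume that $\Gamma$ is finite. Its rows $\Gamma_i=\{l:(i,l)\in\Gamma\}$ are intervals, and we ignore empty rows.

Suppose that a collection of rows has a common point $l_0$. Split it into the parts $l\geq l_0$ and $l<l_0$. In each part, merging the rows that have the same endpoint produces a triangle. By convexity, the rectangles of this triangle lie in rectangles of $\Gamma$. So such a collection gives a bounded operator.

Again by convexity, the indices $i$ split into three intervals, on each of which both endpoints of $\Gamma_i$ are monotone. If they move in opposite directions, the rows are nested and have a common point. Otherwise we may assume that both increase. Let $l_1$ be the right endpoint of the first row. Remove all the rows that contain $l_1$, and repeat to obtain $l_2,l_3,\dots$. The rows removed at step $j$ contain $l_j$ and lie in $(l_{j-1},l_{j+1}]$. These intervals have overlap at most $2$, and the lemma follows.
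\end{proof}

\subsection{The operator off the tubes}

By Lemma \ref{cover}, the set $\C\setminus S$ is covered by at most $C$ annuli $E$ to which Lemma \ref{monomial} applies. Let $S'$ consist of $0$ and all the resulting points $w_j$. It has at most $C$ points, and it contains the constant roots. For $z\in Q\in\mathcal{W}$ put
\[
K^+(z,w)=M(z,w)\,|a(z)^*b(w)|\qquad\text{if }w\notin U_Q\cup S',
\]
and let $K^+=0$ at all other points.

\begin{proposition}\label{global}
The operator with kernel $K^+$ has norm at most $C\sqrt{\mathcal{A}_2}$.
\end{proposition}

\begin{proof}
A square $Q\in\mathcal{W}$ is covered by two punctured discs whose doubles lie in $B(z_Q,4\ell(Q))$. Over that disc, a nonconstant root stays in $B(\varphi_j(z_Q),5\rho_j)$. Apply Lemma \ref{cover} to the closures of these discs and to the points of $S'$. This gives
\begin{equation}\label{row}
\iint_{Q\times\C}(K^+)^2d\omega\,d\sigma\lesssim\mathcal{A}_2 .
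\end{equation}

It is enough to treat $z$ in one annulus $E$. Put
\[
X_i=E\cap\{2^i\leq|z-z_0|<2^{i+1}\},\qquad u_j(i)=c_j2^{q_ji}.
\]
Each $X_i$ meets at most $C$ Whitney squares, so (\ref{row}) also holds with $X_i$ in place of $Q$.

We may also restrict $w$ to those points of $\C\setminus S'$ whose nearest point in $\{0,w_1,\dots,w_\nu\}$ is a given $w_*$. Let $Y_l$ be the part of this set where $2^l\leq|w-w_*|<2^{l+1}$. On $Y_l$,
\[
|w-w_j|\approx v_j(l),\qquad\text{where }v_j(l)=\max(2^l,|w_j-w_*|).
\]
Finally, we may restrict $l$ to one of at most $\nu+1$ intervals on which each $v_j$ is either $2^l$ or constant. Let $\Lambda$ be a large constant.

\emph{Strips.} Fix $j$, and consider the pairs $(i,l)$ with $\Lambda^{-1}<u_j(i)/v_j(l)<\Lambda$. For these pairs $X_i$ interacts only with an annulus $|w-w_j|\approx u_j(i)$. These annuli have bounded overlap as $i$ varies, because $|q_j|\geq C^{-1}$. So this part of the operator is bounded by (\ref{row}).

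\emph{Convex regions.} Every other pair lies, for some $\mathcal{I}\subset\{1,\dots,\nu\}$, in the set
\[
\Gamma=\{(i,l):\ \Lambda u_j(i)\leq v_j(l)\text{ for }j\in\mathcal{I},\quad\Lambda v_j(l)\leq u_j(i)\text{ for }j\notin\mathcal{I}\}.
\]
This set is defined by linear inequalities in $(i,l)$. For $(i,l)\in\Gamma$ we have $M\approx\alpha(z)\beta(w)$ on $X_i\times Y_l$, where
\[
\alpha=M_0\prod_{j\notin\mathcal{I}}u_j(i)^{-s_j},\qquad\beta=\prod_{j\in\mathcal{I}}v_j(l)^{-s_j}.
\]
We apply Lemma \ref{Hardy} to $\alpha a$ and $\beta b$. It is enough to cover the set corresponding to a rectangle $[i_1,i_2]\times[l_1,l_2]\subset\Gamma$ by at most $C$ admissible products.

Put $E'=E\cap\{2^{i_1-1}<|z-z_0|<2^{i_2+1}\}$, and let
\[
\alpha_j=C\max_{[i_1,i_2]}u_j,\qquad\beta_j=C^{-1}\min_{[i_1,i_2]}u_j .
\]
By Lemma \ref{monomial} we have $\beta_j\leq|\varphi_j-w_j|\leq\alpha_j$ on $2E'$. If $\Lambda$ is large enough, every $w\in Y_{l_1}\cup\dots\cup Y_{l_2}$ satisfies
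\[
|w-w_j|>2\alpha_j\quad(j\in\mathcal{I}),\qquad0<|w-w_j|<\beta_j/10\quad(j\notin\mathcal{I}).
\]
Use Lemma \ref{cover} with $\lambda=2$, with the discs of center $w_j$ and radius $\alpha_j$ for $j\in\mathcal{I}$, and with one more disc $D_1$. If $\mathcal{I}$ contains every index, take $D_1=\{0\}$ and $R=\infty$. Otherwise choose $j_0\notin\mathcal{I}$ with $\beta_{j_0}$ least, and take $D_1=\{w_{j_0}\}$ and $R=\beta_{j_0}/10$. In the second case $B(w_{j_0},3R)\subset B(w_j,\beta_j)$ for all $j\notin\mathcal{I}$, unless there is nothing to cover. In both cases the resulting products $E'\times F$ are admissible.
\end{proof}

\subsection{Completion of the proof}

Let $f\in\mathcal{S}_\sigma$ and $g\in\mathcal{S}_\omega$. Write both as sums of test functions on dyadic squares of one small side. At most $C$ of these squares have closures that meet $S\cup S'$, and their contribution is at most $C(\mathfrak{T}+\mathfrak{T}^*)\|f\|\|g\|$. We remove them from $f$ and $g$.

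Now $g$ is supported in finitely many Whitney squares, and
\[
\langle Tf,g\rangle=\sum_{Q\in\mathcal{W}}\langle T(\mathbf{1}_{U_Q}f),\mathbf{1}_Qg\rangle+\sum_{Q\in\mathcal{W}}\langle T(\mathbf{1}_{\C\setminus U_Q}f),\mathbf{1}_Qg\rangle .
\]
By Proposition \ref{local}, the Cauchy--Schwarz inequality and (\ref{overlap}), the first sum is at most $C\mathcal{N}\|f\|\|g\|$ in modulus. Each term of the second sum is carried by finitely many products of squares whose closures miss $Z$. So it is given by the kernel, and the second sum is at most $C\iint K^+|f||g|\,d\sigma\,d\omega$ in modulus. Proposition \ref{global} completes the proof of part (1) of Theorem \ref{main}. Part (2) and Theorem \ref{finite} follow by Section 3. \qed

\section{Failure of testing in two variables}

We prove Theorem \ref{failure}. Let $\Omega=\{1,\dots,2R\}\times\{1,\dots,2R^2\}$. Let $\sigma$ be counting measure on $\Omega$, and let $\omega$ be $\eta^2$ times counting measure on $\Omega+(0,\eta)$, where $0<\eta<1$. In the natural orthonormal bases, the matrix of $T$ converges as $\eta\to0$ to that of
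\[
T_0f(x)=\sum_{n\in\mathbb{Z}}\big(f(x_1-n,x_2-n^2)-f(x_1-n,x_2-n^2-1)\big),\qquad x\in\Omega .
\]
Here $f$ is extended by zero off $\Omega$. Fix $\eta$ so that $\|T-T_0\|\leq1$.

For $f(y)=(-1)^{y_1+y_2}$, every nonzero contribution to $T_0f(x)$ has the sign of $f(x)$. There are at least $R$ such contributions when $x_1>R$ and $x_2>R^2$. Hence $\|T_0\|\geq R/2$, and so $\|T\|\geq R/4$.

Now let $f$ be semialgebraic of bounded complexity. On each vertical line, its real and imaginary parts are monotone on each of a bounded number of intervals. Put $h(y)=f(y)-f(y_1,y_2-1)$. Then
\[
c(y_1):=\sum_{y_2}|h(y_1,y_2)|\leq C\max_{y_2}|f(y_1,y_2)|,
\]
so that $\sum c(y_1)^2\leq C\|f\|^2$.

The function $T_0f$ is the sum over $y$ of $h(y)$ times the indicator of the parabola $y+\{(n,n^2)\}$. Each parabola has at most $2R$ points in $\Omega$, and two different parabolas share at most one point. Therefore
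\[
\|T_0f\|^2\leq2R\sum_{y_1}c(y_1)^2+\Big(\sum_{y_1}c(y_1)\Big)^2\leq CR\,\|f\|^2 .
\]
The adjoint has the same form after a reflection, so it satisfies the same bound. \qed

\end{document}
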